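# Stable nonlocal cones in three dimensions are flat: the thin one-phase problem and the fractional perimeter

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that stable cones in $\mathbb R^3$ for the one-phase problem for $(-\Delta)^s$ are flat for every $s\in(0,\frac12]$. In particular, minimizers of the thin one-phase problem have smooth free boundaries in dimension three. The same method shows that stable nonlocal minimal cones in $\mathbb R^3$ are flat for every order $\sigma\in(0,1)$, which was known only for $\sigma$ near $0$ or $1$. It follows that De Giorgi's conjecture for $(-\Delta)^{\sigma/2}u=u-u^3$ holds in $\mathbb R^4$ for all $\sigma\in(0,1)$.

## 1. Introduction

Consider the functional
$$J(u)=[u]^2+\Lambda\,|\{u>0\}|,\qquad [u]^2=\iint_{\mathbb R^n\times\mathbb R^n}\frac{(u(x)-u(y))^2}{|x-y|^{n+2s}}\,dx\,dy .$$
Only its differences under compactly supported perturbations are used. For $\Lambda>0$ and $u\ge0$ it defines the fractional one-phase problem [CRSi], called the thin one-phase problem when $s=\frac12$. For $\Lambda=0$, $s<\frac12$ and $u=\mathbf 1_\Omega$, it is twice the fractional perimeter of order $\sigma=2s$ [CRSa]. In both problems, regularity reduces to the classification of cones.

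### Previous results

*One-phase problem.* Minimizing cones in $\mathbb R^2$ are flat, so singular sets have dimension at most $n-3$. This is due to De Silva and Savin [DS1] for $s=\frac12$, and to Engelstein, Kauranen, Prats, Sakellaris and Sire [EKPSS] for all $s$. Fernández-Real and Ros-Oton [FR1] classified axially symmetric stable cones for $n\le5$, and conjectured that all stable cones are flat for $n\le6$. Ros-Oton and Weidner [RW] proved planar regularity for general kernels. They point out that $n=3$ is open even for the fractional Laplacian. To our knowledge it was not known for any $s\in(0,1)$. For the Laplacian it is a theorem of Caffarelli, Jerison and Kenig [CJK].

*Fractional perimeter.* Minimizing cones are flat in $\mathbb R^2$ (Savin and Valdinoci [SV1]), and for $n\le7$ when $\sigma$ is close to $1$ (Caffarelli and Valdinoci [CV]). Stable cones in $\mathbb R^3$ are flat for $\sigma$ close to $1$ (Cabré, Cinti and Serra [CCS1]), with extensions to $n\le7$ in [CDSV, H]. Tsiamis [T] recently proved that they are flat for $\sigma$ close to $0$. The intermediate range was open, also for minimizers.

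### Results

We consider two kinds of cones in $\mathbb R^3$. In both, $\Omega$ is a nonempty open cone and $\Omega\cap S^2$ is a smooth domain, possibly disconnected, with nonempty boundary.

* A *Bernoulli cone* is a continuous $u\ge0$, homogeneous of degree $s$, with $(-\Delta)^su=0$ in $\Omega=\{u>0\}$. Here $\Lambda>0$.
* A *perimeter cone* is $u=\mathbf 1_\Omega$. Here $\Lambda=0$ and $s<\frac12$.

A cone is *stable* if, for every $\xi\in C_c^\infty(\mathbb R^3\setminus\{0\};\mathbb R^3)$ with flow $\phi_t$, the function $t\mapsto J(u\circ\phi_t^{-1})-J(u)$ has zero first derivative and nonnegative second derivative at $t=0$. Minimizing cones have this property, as do the stable cones of [FR1, CCS1].

**Theorem A.** *Let $0<s\le\frac12$. Every stable Bernoulli cone in $\mathbb R^3$ has the form $c\,(x\cdot N)_+^s$ with $c>0$ and $N\in S^2$.*

**Theorem B.** *Let $\sigma=2s\in(0,1)$. Every stable perimeter cone in $\mathbb R^3$ is a half-space.*

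**Corollary C.** *Let $0<s\le\frac12$. The free boundary of a minimizer of the fractional one-phase problem is smooth if $n=3$. If $n\ge4$, its singular set has Hausdorff dimension at most $n-4$.*

**Corollary D.** *For every $\sigma\in(0,1)$:*

1. *Minimizers of the $\sigma$-perimeter are smooth if $n=3$. If $n\ge4$, their singular set has Hausdorff dimension at most $n-4$.*
2. *Entire minimizing $\sigma$-minimal graphs in $\mathbb R^4$ are hyperplanes.*
3. *Stable solutions $u:\mathbb R^3\to(-1,1)$ of $(-\Delta)^{\sigma/2}u=u-u^3$ are one-dimensional.*
4. *Solutions $u:\mathbb R^4\to(-1,1)$ of this equation with $\partial_4u>0$ are one-dimensional.*

We do not settle the one-phase problem for $s>\frac12$ or for general kernels.

### Method

Write $Du=N|Du|$, and let $b$ be the mean of $N$ on the unit sphere with respect to $|Du|$. We test stability with a radial Hardy profile times the vector field $N-b$. Its normal component is the tilt $F=1-b\cdot N$.

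Near a half-space, the destabilizing term is quadratic in the oscillation of $N$, while the stabilizing term is quartic. So no separate pinching or compactness argument is needed. Flatness reduces to a pointwise inequality on $S^2$, which we prove by integrating explicit vector fields against $Du$.

The reduction to the sphere by a Hardy profile is standard [CJK, CCS1, FR1, T]. Lemma 1 is a vector-field form of known nonlocal stability inequalities [DPW, CSV, FR1]. Test functions built from the tilt are classical for stable minimal hypersurfaces [SS].

## 2. Stability on the sphere

Let $u$ be a stable cone of either kind, and let $\alpha\in\{s,0\}$ be its degree of homogeneity. In polar coordinates,
$$Du=N|Du|,\qquad |Du|=r^{\alpha+1}\,dr\,dm .$$
For a Bernoulli cone, $m=|\nabla u|\,\mathcal H^2|_{S^2}$. For a perimeter cone, $m=\mathcal H^1|_{\partial\Omega\cap S^2}$.

The unit vector $N$ extends to a smooth $0$-homogeneous map $\mathbb R^3\setminus\{0\}\to\mathbb R^3$. For a perimeter cone, use the gradient of the spherical signed distance near $\partial\Omega$. For a Bernoulli cone, note first that $x\cdot\nabla u=su>0$ in $\Omega$. Near $\partial\Omega\setminus\{0\}$ we have $u=d^sU$, where $d$ is the distance to $\partial\Omega$. The function $U$ is smooth up to the boundary [G, AR] and positive by the Hopf lemma [FR2, Proposition 2.6.6]. Hence $\nabla u=d^{s-1}(sU\nabla d+d\nabla U)$ has a smooth direction.

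In both cases $m(B_\rho(x))\le C\rho^{1+\alpha}$. Since $2s<1+\alpha$,
$$\sup_{x\in S^2}\int|x-y|^{-2s}\,dm(y)<\infty. \tag{2.1}$$

In double integrals, unprimed quantities are evaluated at $x$ and primed ones at $y$. Put $K=|x-y|^{-3-2s}$ and
$$T_\xi=(\xi\cdot N)(\xi\cdot N')+(\xi'\cdot N)(\xi'\cdot N')-2(\xi\cdot N)(\xi'\cdot N').$$
For smooth $\xi$, this function is smooth, symmetric in $(x,y)$, and zero on the diagonal. Therefore $T_\xi=O(|x-y|^2)$, and the integrals involving it below converge absolutely.

**Lemma 1.** *For every $\xi\in C_c^\infty(\mathbb R^3\setminus\{0\};\mathbb R^3)$,*
$$\iint T_\xi K\,d|Du|\,d|Du|\ge0 .$$

*Proof.* Let $\mathcal D_j(v,\xi)$ be the $j$-th derivative at $t=0$ of $[v\circ\phi_t^{-1}]^2-[v]^2$. If $\operatorname{supp}\xi\subset B_\rho$, a change of variables writes this difference as
$$\iint_{B_{2\rho}\times B_{2\rho}}(v-v')^2(K_t-K)+2\iint_{B_\rho\times B_{2\rho}^c}(v^2-2vv')(K_t-K),$$
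where $K_t=|\phi_tx-\phi_ty|^{-3-2s}\det D\phi_t(x)\det D\phi_t(y)$. Each $t$-derivative of $K_t$ is bounded by a multiple of $K$. So $\mathcal D_1$ and $\mathcal D_2$ are continuous in $v$ under $H^s_{\rm loc}$ convergence with a uniform bound $|v|\le C(1+|x|)^s$.

We approximate $u$ by functions $v_\varepsilon$ that are smooth away from $0$ and satisfy $\nabla v_\varepsilon=N|\nabla v_\varepsilon|$. Fix a smooth nondecreasing $\vartheta$ with $\vartheta=0$ on $[0,1]$ and $\vartheta=1$ on $[2,\infty)$. In the Bernoulli and perimeter cases respectively, take
$$v_\varepsilon=\int_0^u\vartheta(t/\varepsilon)\,dt,\qquad v_\varepsilon=\vartheta\big(\varepsilon^{-1}\operatorname{dist}_{S^2}(x/|x|,S^2\setminus\Omega)\big).$$

Let $v=v_\varepsilon$ and $f=\xi\cdot\nabla v$, and let $\langle\cdot,\cdot\rangle$ be the bilinear form of $[\cdot]^2$. Then
$$\mathcal D_1(v,\xi)=-2\langle v,f\rangle,\qquad \mathcal D_2(v,\xi)=2\langle f,f\rangle+2\langle v,\xi\cdot\nabla f\rangle .$$
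Using $\xi\cdot\nabla f+f\operatorname{div}\xi=\operatorname{div}(f\xi)$ and integrating by parts,
$$\mathcal D_2(v,\xi)-\mathcal D_1(v,\xi\operatorname{div}\xi)=2\langle f,f\rangle-2\sum_i\langle\partial_iv,f\xi_i\rangle=2\iint T_\xi K\,|\nabla v|\,|\nabla v|'. \tag{2.2}$$

Let $\varepsilon\to0$. In the Bernoulli case both sides converge by dominated convergence. In the perimeter case, $v_\varepsilon$ is bounded in $L^\infty\cap BV_{\rm loc}$ and converges in $L^1_{\rm loc}$, hence in $H^s_{\rm loc}$. The measures $|\nabla v_\varepsilon|\,dx$ converge weakly to $|Du|$ and have uniformly quadratic growth. Since $T_\xi K=O(|x-y|^{-1-2s})$ near the diagonal and $1+2s<2$, the right side converges too. Thus (2.2) holds for $u$.

The second variation of volume along $\xi$ is $\int_\Omega\operatorname{div}(\xi\operatorname{div}\xi)$, which is also its first variation along $\xi\operatorname{div}\xi$. So for $v=u$, the left side of (2.2) is the second variation of $J$ along $\xi$ minus a first variation of $J$. It is nonnegative by stability. ∎

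For $x,y\in S^2$ at angle $\theta$, set
$$h=\sin^2\tfrac\theta2,\qquad \beta=\tfrac32+s,\qquad C_\beta=\int_{\mathbb R}(1+w^2)^{-\beta}\,dw,$$
$$k_t(x,y)=\frac1{2C_\beta}\int_{\mathbb R}\frac{\cosh(t\tau)}{(\sinh^2\frac\tau2+h)^{\beta}}\,d\tau .$$
Let $a=\alpha+\frac12-s$. Thus $a=\frac12$ for Bernoulli cones and $a=\frac12-s$ for perimeter cones. Define
$$k=k_a,\qquad R=k_a-k_0\ge0,\qquad g=h^{-s},\qquad \ell=\frac{g-1}{4s},\qquad R_*=1-\frac\pi4<0.215 .$$

**Lemma 2.** *For $0<s\le\frac12$,*
$$k_{1/2}=h^{-1-s},\qquad k\ge\tfrac\pi4h^{-1-s},\qquad R\le4a^2(R_*+\ell), \tag{2.3}$$
$$0\le\ell\le\tfrac12(h^{-1/2}-1),\qquad \ell\le\tfrac g4\log\tfrac1h. \tag{2.4}$$

*Proof.* The substitution $w=\sinh(\tau/2)$ gives the formula for $k_{1/2}$, and also
$$S(h):=k_{1/2}-k_0=\frac1{C_\beta}\int_{\mathbb R}\Big(1-\frac1{\sqrt{1+w^2}}\Big)(w^2+h)^{-\beta}\,dw .$$
Rescaling $w$ by $\sqrt h\le1$ shows that $S(h)\le(1-C_{\beta+1/2}/C_\beta)\,h^{-1-s}$. Since $\beta\mapsto C_\beta$ is log-convex, $C_{\beta+1/2}/C_\beta\ge C_2/C_{3/2}=\pi/4$. Hence $k\ge k_0\ge\frac\pi4h^{-1-s}$ and $S(1)\le R_*$.

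Next, $1-(1+w^2)^{-1/2}\le w^2/2$ and an integration by parts give
$$-\frac{dS}{dh}\le\frac\beta{2C_\beta}\int_{\mathbb R} w^2(w^2+h)^{-\beta-1}\,dw=\tfrac14h^{-1-s}.$$
So $S\le R_*+\ell$. Comparing power series gives $\cosh(a\tau)-1\le4a^2(\cosh\frac\tau2-1)$, hence $R\le4a^2S$.

Finally, (2.4) holds because $(h^{-s}-1)/s$ increases with $s$, and because $g-1\le g\log g$. ∎

**Lemma 3.** *For every smooth $Z:S^2\to\mathbb R^3$,*
$$\iint\big\{k\,T_Z+2R\,(Z\cdot N)(Z'\cdot N')\big\}\,dm\,dm\ge0 .$$

*Proof.* Apply Lemma 1 to $\xi(rx)=r^{-a}\zeta(\log r)Z(x)$, where $\zeta\in C_c^\infty(\mathbb R)$ and $\int\zeta^2=1$. With $\tau=\log(r/r')$ we have $|rx-r'y|^2=4rr'(\sinh^2\frac\tau2+h)$. So $K\,d|Du|\,d|Du|$ is a constant multiple of
$$(rr')^a\,(\sinh^2\tfrac\tau2+h)^{-\beta}\,\frac{dr}r\,\frac{dr'}{r'}\,dm\,dm .$$
Integrating in $r$ and $r'$ gives the claimed inequality with $R$ replaced by $k_a-\tilde k$, where
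$$\tilde k=\frac1{2C_\beta}\int_{\mathbb R}\frac{\int\zeta(t)\zeta(t+\tau)\,dt}{(\sinh^2\frac\tau2+h)^\beta}\,d\tau .$$
We have $0\le1-\int\zeta(t)\zeta(t+\tau)\,dt\le\frac12\tau^2\|\dot\zeta\|_2^2$, so $|k_0-\tilde k|\le C\|\dot\zeta\|_2^2\,h^{-s}$. Let $\|\dot\zeta\|_2\to0$ and use (2.1). ∎

## 3. A flatness criterion

From now on stability is used only through Lemma 3, which is homogeneous in $m$. We therefore normalize $m(S^2)=1$, multiplying $u$ by a constant. Define
$$\delta=1-N\cdot N',\qquad b=\int N\,dm,\qquad F(x)=1-b\cdot N(x)=\int\delta\,dm(y)\in[0,2],$$
$$\mathcal C(x)=\int k\,\delta\,dm(y),\qquad \mathcal R(x)=\int R\,dm(y).$$
Both $\mathcal C$ and $\mathcal R$ are bounded on the support of $m$, by (2.1).

**Proposition 4.** *Suppose there is $\kappa\in\mathbb R$ such that*
$$F^2\,\mathcal R<\big(\kappa+(1-\kappa)F\big)\,\mathcal C\qquad m\text{-a.e. on }\{F>0\}. \tag{3.1}$$
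*Then $N$ is constant $m$-a.e.*

*Proof.* For $v\in\mathbb R^3$, take $Z=N+v-(v\cdot N)N$ in Lemma 3. Then $Z\cdot N=1$ and $T_Z=-\delta\,(2-v\cdot N-v\cdot N')$. Hence
$$\int(1-v\cdot N)\,\mathcal C\,dm\le\int\mathcal R\,dm .$$
Since $v$ is arbitrary, $\int N\mathcal C\,dm=0$. In particular,
$$\int\mathcal C\,dm=\int F\mathcal C\,dm. \tag{3.2}$$

Now take $Z=N-b$. Then $Z\cdot N=F$ and $Z\cdot N'=F'-\delta$, so $T_Z=-\delta\,(F+F')$. Lemma 3 and $2FF'\le F^2+F'^2$ give
$$\int F\mathcal C\,dm\le\iint R\,FF'\,dm\,dm\le\int F^2\mathcal R\,dm. \tag{3.3}$$

If $N$ is not constant, then $|b|<1$, so $F>0$ $m$-a.e. Integrating (3.1) and using (3.2) then contradicts (3.3). ∎

If $N$ is constant, $u$ is a nondecreasing function of $x\cdot N$. By homogeneity it is then a multiple of $(x\cdot N)_+^s$ or of $\mathbf 1_{\{x\cdot N>0\}}$. So Theorems A and B follow once we verify (3.1).

## 4. Proof of Theorem B

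Let $\Gamma=\partial\Omega\cap S^2$. Fix $x\in\Gamma$, and write $N=N(x)$, which is orthogonal to $x$. Use spherical coordinates $(\theta,\varphi)$ with pole $x$, with $\varphi=0$ in the direction $N$. Let $e_\theta,e_\varphi$ be the associated orthonormal frame. At $y\in S^2$, the tangential part of the fixed vector $N$ is
$$N^{\top}=\cos\theta\cos\varphi\,e_\theta-\sin\varphi\,e_\varphi .$$

Put $\lambda=1-2s\in(0,1)$ and $L=\ell+\frac14$. By (2.3), $R\le\lambda^2L$. Define
$$\chi=L\sin\theta,\qquad V=L\cos\varphi\,e_\theta-\chi_\theta\sin\varphi\,e_\varphi .$$
The field $V$ is the gradient of $\chi\sin\varphi$ rotated by a right angle. Since $2s<1$, this function is continuous on $S^2$ and absolutely continuous along each closed curve of $\Gamma$. Therefore
$$\int V\cdot N'\,dm(y)=0. \tag{4.1}$$

Let $\gamma=\frac38(h^{-1}-1)$. We claim that
$$|\gamma N^\top-V|\le\tfrac34+\gamma-\lambda L. \tag{4.2}$$
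It suffices to bound the four numbers $\pm(\gamma\cos\theta-L)$ and $\pm(\gamma-\chi_\theta)$ by the right side.

Using $\cos\theta=1-2h$, $\sin^2\theta=4h(1-h)$ and $g=1+4s\ell$, we compute
$$\chi_\theta=(1-2h)L-\tfrac12g(1-h)=\lambda\ell-2(1-s)h\ell-\tfrac14 .$$
By (2.4), $2h\ell\le\sqrt h-h\le\frac14$. Hence $\lambda L-\frac34\le\chi_\theta\le L$. The lower bound handles $\gamma-\chi_\theta$, and clearly $\gamma\cos\theta-L\le\gamma-\lambda L$.

The other two numbers are both at most $L-\gamma\cos\theta$. So it remains to check that $2L\le\frac34+\gamma(1+\cos\theta)$. By (2.4), $2L\le h^{-1/2}-\frac12\le\frac1{2h}$, and
$$\tfrac34+\gamma(1+\cos\theta)-\frac1{2h}=\frac{3h^2-3h+1}{4h}>0 .$$
This proves (4.2).

Since $N'$ is a unit tangent vector at $y$, (4.2) implies
$$\lambda L\le\tfrac34+\gamma\,\delta+V\cdot N' .$$
Set $I=\int h^{-1}\delta\,dm(y)\ge F$. Integrating and using (4.1) gives
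$$\mathcal R\le\lambda\big(\tfrac34+\tfrac38(I-F)\big).$$
Since $F\le2$, and $\mathcal C\ge\frac\pi4I$ by (2.3),
$$F\mathcal R\le\tfrac34\lambda I\le\tfrac3\pi(1-2s)\,\mathcal C .$$
Where $F>0$ we also have $\mathcal C>0$. So (3.1) holds with $\kappa=0$. ∎

## 5. Proof of Theorem A

Now $k=h^{-1-s}=g/h$ and $R\le R_*+\ell$. Fix $x\in\Omega\cap S^2$ and write $N=N(x)$ and $F=F(x)$. Note that $N\cdot x>0$. Integrals in this section are over $y\in S^2$ with respect to area.

Put $X=\nabla u(y)$ and
$$p=|X|+N\cdot X,\qquad q=|X|-N\cdot X .$$
The component of $X$ orthogonal to $N$ has length $\sqrt{pq}$. Moreover,
$$\int p=2-F,\qquad\int q=F,\qquad D:=\int(k-1)\,q=\mathcal C(x)-F\ge0 .$$

Write $y=\cos\theta\,x+\sin\theta\,\omega$, with $\omega$ a unit vector orthogonal to $x$. Let $N_\Pi$ be the projection of $N$ onto the plane spanned by $x$ and $\omega$, and let $\nu=|N_\Pi|\le1$. Finally, set
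$$\eta=4h\ell,\qquad W=\frac{(\eta+g/2)^2}g,\qquad E=\int W\nu^2p .$$
By (2.4),
$$0\le\eta\le2(\sqrt h-h)\le\tfrac12. \tag{5.1}$$

We first bound $\mathcal R$ in terms of $E$, using the equation for $u$. We then bound $E$, using only that $X$ is a gradient.

### Two identities

If $\phi$ is smooth away from $0$ and homogeneous of degree $-1-s$, then
$$\int\nabla\phi\times X=0. \tag{5.2}$$
Indeed, $\partial_i\phi\,\partial_ju-\partial_j\phi\,\partial_iu$ is the divergence of $u(\partial_i\phi\,e_j-\partial_j\phi\,e_i)$. This field is homogeneous of degree $-2$, so it has the same flux through all spheres centred at $0$.

Since $X$ is integrable, and bounded near $x$, (5.2) extends by approximation to all $\phi\in W^{1,1}(S^2)$ that are locally Lipschitz away from $x$.

**Lemma 5.** *Let $P=\ell\,y+\frac k8(y-x)$. With principal values at $x$,*
$$\int P\times X=0,\qquad\int P\cdot X=-\frac14\int u\le0 .$$

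*Proof.* Let $\phi$ be the extension of $g$ that is homogeneous of degree $-1-s$. On $S^2$,
$$-\nabla\phi=g\,y+\tfrac s2k\,(y-x)=4sP+y .$$
Apply (5.2) to the extensions of $1$ and of $\min\{g,M\}$, and let $M\to\infty$. This gives the first identity. Since $y\cdot X=su$, the second is equivalent to $\int\nabla\phi\cdot X=0$.

Let $v\in W^{1,1}_{\rm loc}$ be homogeneous of degree $s$ and smooth near $x$. We claim that
$$\int\nabla\phi\cdot\nabla v=c_1(-\Delta)^sv(x)+c_2v(x), \tag{5.3}$$
where all constants $c_i$ depend only on $s$. We may average $v$ over rotations about $x$, after which the integrals below converge absolutely.

On functions of $h$ we have $\Delta_{S^2}=\partial_h\,h(1-h)\,\partial_h$. Hence $\Delta_{S^2}g=s^2k+s(1-s)g$. Also $\nabla\phi\cdot\nabla v=\nabla_{S^2}g\cdot\nabla_{S^2}v-s(1+s)gv$. Integration by parts gives
$$\int\nabla\phi\cdot\nabla v=-s^2\int(v-v(x))\big(k+\tfrac2sg\big)+c_3v(x).$$
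On the other hand, apply $(-\Delta)^s$ to $v-v(x)|\cdot|^s$ and use polar coordinates. This gives
$$(-\Delta)^sv(x)=-c_4\int(v-v(x))\,k_{3/2}+c_5v(x),\qquad c_4>0 .$$
Now $\cosh\frac{3\tau}2=(1+4\sinh^2\frac\tau2)\cosh\frac\tau2$ and $\int_{\mathbb R} w^2(1+w^2)^{-\beta}dw=C_\beta/(2s)$. So $k_{3/2}=k+\frac2sg$, which proves (5.3).

To find $c_2$, take $v(y)=(x\cdot y)_+^s$, which is $s$-harmonic near $x$. The left side of (5.3) is then a multiple of
$$\int_0^1t^{s-1}(1-t)^{-s}(s-t)\,dt=\big[t^s(1-t)^{1-s}\big]_0^1=0 .$$
Hence $c_2=0$. Taking $v=u$ in (5.3) finishes the proof. ∎

### The bound for $\mathcal R$

**Lemma 6.** *With $\lambda=\frac1{2(1-s)}\in(\frac12,1]$,*
$$\mathcal R(x)\le R_*+0.092\,D+\lambda\Big(1-\tfrac34F+\sqrt{DE}\Big).$$

*Proof.* Let $V=(P\cdot x)N-(P\cdot N)x+(N\cdot x)P$. Then
$$V\cdot X=(P\times X)\cdot(x\times N)+(N\cdot x)\,P\cdot X ,$$
so $\int V\cdot X\le0$ by Lemma 5.

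Since $P$ lies in the plane of $x$ and $\omega$,
$$V=(P\cdot x)N+(P\cdot\omega)\big[(N\cdot x)\,\omega-(N\cdot\omega)\,x\big].$$
The bracket is orthogonal to $N$ and has length $\nu$. Direct computation gives
$$2\lambda\,P\cdot x=\ell-\lambda\big(\eta+\tfrac12\big),\qquad 2\,P\cdot\omega=\big(\eta+\tfrac g2\big)\sqrt{\tfrac{1-h}h}\le\sqrt{W(k-1)} .$$
The last inequality uses
$$k-1\ge g\,\frac{1-h}h. \tag{5.4}$$
By Cauchy–Schwarz, $\int V\cdot X\le0$ therefore implies
$$\int\Big(\ell-\lambda\big(\eta+\tfrac12\big)\Big)\frac{p-q}2\le\lambda\sqrt{DE}.$$

Now use $|X|=\frac{p-q}2+q$ and $\eta\le\frac12$ to get
$$\int\ell\,|X|\le\lambda\Big(\frac12\int p-\frac14\int q+\sqrt{DE}\Big)+\int\ell\,(1-2\lambda h)\,q .$$
By (2.4), (5.4) and $h\log\frac1h\le1/e$,
$$\ell\,(1-2\lambda h)\le\ell\,(1-h)\le\tfrac14\,h\log\tfrac1h\,(k-1)\le0.092\,(k-1).$$
Since $\mathcal R\le R_*+\int\ell|X|$, the lemma follows. ∎

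### The bound for $E$

**Lemma 7.** $E\le\frac{13}8(2-F)+\frac1{14}D$.

*Proof.* Let $z=\sqrt h=\sin\frac\theta2$ and $z_0=2^{-1/(2s)}\le\frac12$. Consider the cap $G=\{g>2\}=\{z<z_0\}$. Outside $G$ we have $1\le g\le2$, so (5.1) gives
$$W\le\frac{(g+1)^2}{4g}\le\frac98. \tag{5.5}$$

Put $\chi=2(z_0-z)_+$ and $\psi=\chi/\sin\theta$. On $G$, also put $w=1-2z\in(0,1]$, so that $\chi\le w$ and $\eta\le\frac12(1-w^2)$.

The function $z(g-2)=z^{1-2s}-2z$ is concave, and it vanishes at $z_0$ with slope $-4s\ge-2$. So on $G$ we have $g-2\le\chi/z\le2\psi$. Since $W=\frac g4+\eta+\frac{\eta^2}g$,
$$W\le\tfrac12(1+\psi)+\tfrac58(1-w^2)\qquad\text{on }G. \tag{5.6}$$

Extend $\chi$ homogeneously of degree $-1-s$, and $\omega$ of degree $0$. On $G$,
$$|\nabla\chi|=\sqrt{\cos^2\tfrac\theta2+(1+s)^2\chi^2}\le1+\tfrac98w^2. \tag{5.7}$$
Apply (5.2) to the components of $A=\chi\omega$. This gives
$$\int\big[(\operatorname{div}A)N-\partial_NA\big]\cdot X=0 .$$
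On $S^2$ we have $\operatorname{div}\omega=1/\sin\theta$ and $\partial_N\omega=(N-N_\Pi)/\sin\theta$. Hence
$$(\operatorname{div}A)N-\partial_NA=\psi N_\Pi+\nabla\chi\times(N\times\omega).$$
Therefore
$$2\int_G\psi\,N_\Pi\cdot X\le\int_G|\nabla\chi|\,(p+q). \tag{5.8}$$

The vector $N_\Pi-\nu^2N$ is orthogonal to $N$ and has length $\nu\sqrt{1-\nu^2}$. Thus
$$2\psi\,N_\Pi\cdot X\ge\psi\nu^2(p-q)-2\psi\nu\sqrt{(1-\nu^2)pq}\ge\psi\nu^2p-(1-\nu^2)p-(\psi+\psi^2)q .$$
Together with (5.8), this gives
$$\int_G(1+\psi)\nu^2p\le\int_G\big(1+|\nabla\chi|\big)p+\int_G\big(\psi+\psi^2+|\nabla\chi|\big)q. \tag{5.9}$$

To bound the last coefficient, let $j=\frac w{1-w}=\frac1{2z}-1$. Then $\psi\le j/\sqrt{1-h}$. On $G$ we have $h(1+j)=z/2\le\frac14$ and $1-h\ge\frac34$, so
$$\psi+\psi^2\le\frac{j+j^2}{1-h}\le j+j^2+\frac j3,\qquad \tfrac98w^2=\tfrac98w(1-w)\,j\le\tfrac9{32}\,j .$$
Also $k\ge2/h\ge8$ on $G$. With (5.7), we obtain
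$$\psi+\psi^2+|\nabla\chi|\le(1+j)^2=\frac1{4h}\le\frac k8\le\frac{k-1}7. \tag{5.10}$$

Combining (5.6), (5.7), (5.9) and (5.10),
$$\int_GW\nu^2p\le\int_G\Big(1+\tfrac9{16}w^2+\tfrac58(1-w^2)\Big)p+\frac D{14}\le\frac{13}8\int_Gp+\frac D{14}.$$
Adding the contribution from outside $G$, bounded by (5.5), proves the lemma. ∎

### Conclusion

Assume $F>0$, and set
$$\Phi=\max\{F,F^2\},\qquad\Theta=\frac2{5F^2}+\frac3{5F}.$$
We have $\sqrt{DE}\le\frac7{8\Phi}D+\frac{2\Phi}7E$ and $\lambda\le1$. So Lemmas 6 and 7 give
$$\mathcal R(x)\le R_*+\max\{B_1,0\}+B_2D,$$
where
$$B_1=1-\tfrac34F+\tfrac{13}{28}\,\Phi\,(2-F),\qquad B_2=0.092+\frac7{8\Phi}+\frac\Phi{49}.$$
We check two inequalities for $0<F\le2$.

**(i) $B_2\le\Theta$.** If $F\le1$, then $\Theta\ge\frac1F\ge\frac7{8F}+\frac18$, and $0.092+\frac1{49}<\frac18$.

If $1\le F\le2$, the claim reads
$$0.092F^2+\tfrac78+\tfrac1{49}F^4\le\tfrac25+\tfrac35F .$$
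The left side is convex and the right side is affine, so it suffices to check the endpoints. At $F=1$ the left side is below $0.99$ and the right side is $1$. At $F=2$ the left side is below $1.57$ and the right side is $1.6$.

**(ii) $R_*+\max\{B_1,0\}<\Theta F$.** Since $\Theta F\ge\frac45>R_*$, it suffices to show
$$0.615+\tfrac{13}{28}\,\Phi\,(2-F)<\frac2{5F}+\frac34F .$$
If $F\le1$, then $\Phi(2-F)\le1$. The left side is below $1.08$, and the right side is at least $2\sqrt{3/10}>1.09$.

If $F\ge1$, then $\Phi(2-F)\le F$. The claim follows from $\frac2{5F}+\frac27F\ge4/\sqrt{35}>0.67$.

By (i) and (ii), $\mathcal R(x)<\Theta\,(F+D)=\Theta\,\mathcal C(x)$. This is (3.1) with $\kappa=\frac25$, and Theorem A follows. ∎

## 6. Proofs of the corollaries

**Corollary C.** Let $n_s^*$ be the first dimension with a nonflat minimizing cone. By [DS1, EKPSS], $n_s^*\ge3$, and the singular set of a minimizer is empty for $n<n_s^*$ and has dimension at most $n-n_s^*$ otherwise. The regular part of the free boundary is $C^\infty$, by [DS2] for $s=\frac12$ and by [L] for general $s$.

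A minimizing cone in $\mathbb R^3$ has no singular rays, since $n_s^*\ge3$. It is therefore a stable Bernoulli cone, and it is flat by Theorem A. Hence $n_s^*\ge4$. ∎

**Corollary D.** (1) By [SV1, CRSa, BFV], a nontrivial minimizing cone in $\mathbb R^3$ is smooth away from $0$. It is flat by Theorem B. The claim follows from the dimension reduction of [CRSa].

(2) Figalli and Valdinoci [FV] prove that entire minimizing graphs in $\mathbb R^{n+1}$ are flat whenever there are no singular minimizing cones in $\mathbb R^n$.

(3) The main theorem of [CCS2], for $n=3$, gives this conclusion for every $\sigma$ for which the stable cones in $\mathbb R^3$ that are smooth away from $0$ are half-spaces. That hypothesis is Theorem B.

(4) We follow the scheme of [CCS2, §1.4]. The limits of $u$ as $x_4\to\pm\infty$ are constants or stable solutions in $\mathbb R^3$. They are one-dimensional by (3). As shown in [CCS2], this implies that $u$ is a minimizer.

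Along subsequences, the blow-downs of $u$ converge to a nontrivial minimizing cone $\Omega\subset\mathbb R^4$, with local Hausdorff convergence of level sets [SV2, CCS2]. By (1), $\partial\Omega$ is smooth away from $0$. Its inner normal satisfies $N_4\ge0$.

For each $v\in\mathbb R^4$, the function $f=v\cdot N$ solves the Jacobi equation [DPW]
$$\mathrm{p.v.}\int_{\partial\Omega}\frac{f(y)-f(x)\,N(x)\cdot N(y)}{|x-y|^{4+\sigma}}\,d\mathcal H^3(y)=0 .$$
So if $f\ge0$ vanishes at one point, it vanishes identically. This leaves two cases.

If $N_4\equiv0$, then $\Omega$ is a cylinder over a minimizing cone in $\mathbb R^3$, and is flat. If $N_4>0$, let $M_i$ be the maximum of $N_i/N_4$ on $\partial\Omega\cap S^3$. Then $M_iN_4-N_i\ge0$ vanishes somewhere, hence everywhere, so $N$ is constant.

Thus every blow-down is a half-space. By Dipierro, Serra and Valdinoci [DSV], a solution with asymptotically flat level sets is one-dimensional. ∎
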